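\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\di}{{\rm d}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\supp}{{\rm supp\,}}
\newcommand{\dv}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\begin{document}

\title{Towards quantum unique ergodicity in higher rank:\\ the Haar component of quantum limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Joint eigenfunctions of the invariant differential operators on a compact locally symmetric space $\Gamma\backslash G/K$ are considered in the limit of large regular spectral parameter. For $G=\SL_n(\R)$, $n\geq3$, and an arbitrary cocompact lattice, every limit of their probability densities is shown to dominate $2^{1-n}$ times the uniform measure. The same is proved, with a constant depending only on the root system, for all split simple groups of rank at least two except $G_2$, $F_4$, and $E_8$. No Hecke operators are used. The proof rests on a duality theorem: if a part of a quantum limit is carried by a subspace of a horospherical group, then a part of at least the same mass is invariant under the annihilator of that subspace in the opposite group.
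\end{abstract}

\section{Introduction}

Let $G$ be a connected linear simple Lie group split over $\R$, let $K$ be a maximal compact subgroup, and let $\Gamma$ be a cocompact lattice. We write $\Omega=\Gamma\backslash G$ and denote by $m$ the Haar probability measure on $\Omega$. Consider normalized joint eigenfunctions $\varphi_j$ of the invariant differential operators on $\Omega/K$, with spectral parameters $\lambda_j$. The sequence is called {\it nondegenerate} if $|\lambda_j|\to\infty$ and $\lambda_j/|\lambda_j|$ converges to a point lying on no wall of a Weyl chamber. The quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RS}, carried over to this setting by Silberman and Venkatesh~\cite{SV1}, predicts that $|\varphi_j|^2m$ converges weakly to $m$.

For eigenfunctions that are also Hecke eigenfunctions, the conjecture was proved by Lindenstrauss~\cite{L} on compact congruence surfaces, and by Silberman and Venkatesh~\cite{SV2} on quotients defined by division algebras of prime degree. Much less is known without Hecke operators. In negative curvature, there are the entropy bounds of~\cite{A,AN} and the full support theorem of Dyatlov and Jin~\cite{DJ} for hyperbolic surfaces. The fractal uncertainty principle behind the latter was extended to higher dimensions by Cohen~\cite{C}. A recent survey is~\cite{N}.

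In higher rank, the best result known to us is that of Anantharaman and Silberman~\cite{AS}. They showed that every limit has a {\it Haar component}, i.e., dominates a positive multiple of $m$, in two cases. The first is $G=\SL_3(\R)$, where the weight of this component is at least $1/4$. The second is that of lattices in $\SL_n(\R)$ defined by division algebras. The existence of a Haar component remained open for general lattices in $\SL_n(\R)$, $n\geq4$, and for the other simple groups.

The obstacle is the presence of large compact orbits. Suppose that $\Omega$ contains a compact orbit of the subgroup of $\SL_n(\R)$ with diagonal blocks of sizes $n-1$ and $1$. Average the homogeneous measure on this orbit over the Weyl group. The result is singular, but in every direction its entropy is $(n-2)/n$ times the maximal one. For $n\geq4$, even a bound by half of the maximal entropy cannot exclude it.

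In this work, we prove that if $G$ has rank at least two and is not of type $G_2$, $F_4$, or $E_8$, then every nondegenerate sequence satisfies
\begin{equation}
\liminf_{j\to\infty}\int_O|\varphi_j|^2\,\di m\ \geq\ c\,m(O)\quad\mbox{for all open }O\subset\Omega.
\label{main}
\end{equation}
Here $c>0$ depends only on the root system, and $c=2^{1-n}$ for $\SL_n(\R)$. In particular, all split symplectic and orthogonal simple groups of higher rank are covered.

The plan of the proof has an analogue in another subject. In his extension of the Osterwalder--Schrader theorem, Smirnov~\cite{S} localizes a functional of several variables by a {\it strong carrier}, which is a product of cones, one for each variable. Such a localization can be handled one factor at a time. A Paley--Wiener theorem turns it into regularity along the dual cone, and the information obtained in different frames is then combined. Our argument resembles this scheme, with root groups as the factors and horospherical subgroups as the frames. We borrow the term ``strong carrier'' from~\cite{S}; our functionals are positive, so Borel sets take the place of analytic test functions.

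The ingredients of the proof have the following origins. The structure of invariant measures is taken from Einsiedler and Katok~\cite{EK1,EK2}, as it is in~\cite{AS}. The use of localized vectors and central elements goes back to~\cite{Z,SV1}; see also~\cite{NV}. For quantized toral automorphisms, Faure and Nonnenmacher~\cite{FN} and Brooks~\cite{B} found that a concentrated part of a quantum limit forces a spread part of at least equal mass, and our duality is of this kind. Its proof uses the familiar fact that a sharp measurement of position destroys all information about momentum; compare~\cite{W}.

In Sec.~\ref{s2}, we define carriers of an invariant measure and determine them. Sec.~\ref{s3} constructs the lift of a quantum limit from vectors localized at the Planck scale. In Sec.~\ref{s4}, this lift is shown to give both marginals of a positive functional of two variables. The duality theorem is derived in Sec.~\ref{s5} and the main result in Sec.~\ref{s6}. Sec.~\ref{s7} describes what remains open. Two computations are deferred to Appendices~A and~B.

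\section{Strong carriers}
\label{s2}

Let $\g$ be the Lie algebra of $G$, $\dv{\cdot}{\cdot}$ its Killing form, and $\vartheta$ the Cartan involution fixing $K$. Let $\ga$ be a Cartan subalgebra on which $\vartheta=-1$, let $A=\exp\ga$, and let $\Phi$ be the root system. We assume that $\dim\ga\geq2$ and identify $\ga$ with its dual. The root vectors are normalized by $E_{-\alpha}=-\vartheta E_\alpha$ and $\dv{E_\alpha}{E_{-\alpha}}=1$, and we put $U_\alpha=\exp\R E_\alpha$. The group $G$ acts on $\Omega$ from the right.

A nonzero $X\in\ga$ is {\it minuscule} if $\alpha(X)\in\{0,\pm1\}$ for all roots $\alpha$. There are finitely many such elements. For each of them, we set $\Phi_X=\{\alpha:\alpha(X)=1\}$, $k=|\Phi_X|$, and
$$
n(x)=\exp\sum\nolimits_{\alpha\in\Phi_X}x_\alpha E_\alpha,\qquad x\in\R^k.
$$
The map $n$ is an isomorphism of the additive group $\R^k$ onto the horospherical subgroup $N_X$ of $\exp X$.

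\begin{defin}
Let $\mu$ be a finite measure on $\Omega$ and let $C\subset\Omega$ be $\sigma$-compact. A closed cone $V\subset\R^k$ is a {\it carrier of $\mu$ at $C$} if
$$
\mu\bigl(C\,n(\R^k\setminus V)\bigr)=0.
$$
It is a {\it strong carrier} if it is also a product of cones in the coordinate axes.
\end{defin}

\begin{lemma}
\label{l1}
A finite intersection of carriers of $\mu$ at $C$ is a carrier of $\mu$ at $C$.
\end{lemma}

\begin{proof}
The set $C\,n(\R^k\setminus\bigcap_iV_i)$ is the union of the null sets $C\,n(\R^k\setminus V_i)$.
\end{proof}

The strong carriers that we shall meet are the subspaces
$$
V_S=\{x\in\R^k: x_\alpha=0\mbox{ for all }\alpha\in S\},\qquad S\subset\Phi_X.
$$
To find them, we use the following known properties of leafwise measures. Statement (b) is the product structure theorem, (c) is the entropy formula, and (d) is the high entropy theorem of~\cite{EK1,EK2}. A complete exposition, including (a), is given in~\cite[Secs.~6--9]{EL}.

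\begin{theorem}
\label{t1}
Let $\mu$ be an $A$-invariant probability measure on $\Omega$. There are a Borel set $\Omega_0$ of full measure and, for each group $U$ of the form $U_\alpha$ or $N_X$, a measurable family of Radon measures $\mu^U_z$ on $U$, $z\in\Omega_0$, with the following properties.
\begin{itemize}
\item[\rm(a)] If $u\in U$ and both $z$ and $zu$ belong to $\Omega_0$, then $u\in\supp\mu_z^U$.
\item[\rm(b)] The measure $\mu_z^{N_X}$ is proportional to the product of the measures $\mu_z^{U_\alpha}$, $\alpha\in\Phi_X$.
\end{itemize}
Let $\Psi(z)$ be the set of roots $\alpha$ for which $\supp\mu_z^{U_\alpha}\ne\{e\}$. For almost every $A$-ergodic component $\mu'$ of $\mu$, the set $\Psi(z)$ equals a fixed set $\Psi$ for $\mu'$-almost all $z$, and
\begin{itemize}
\item[\rm(c)] there are $s_\alpha>0$ such that, for all $H\in\ga$, the entropy of $\exp H$ with respect to $\mu'$ is $\sum_{\alpha\in\Psi}s_\alpha\max(\alpha(H),0)$;
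\item[\rm(d)] if $\alpha,\beta\in\Psi$ and $\alpha\ne\pm\beta$, then $\mu'$ is invariant under the commutator of some nontrivial elements of $U_\alpha$ and $U_\beta$.
\end{itemize}
\end{theorem}

By a {\it subsystem} we mean a set $\Psi\subset\Phi$ such that $\Psi=-\Psi$ and $(\Psi+\Psi)\cap\Phi\subset\Psi$. The next lemma is a standard consequence of Theorem~\ref{t1}.

\begin{lemma}
\label{l2}
For $\mu$-almost all $z$, the set $\Psi(z)$ is a subsystem. Moreover, $\mu\geq w_0m$, where $w_0=\mu\{z:\Psi(z)=\Phi\}$.
\end{lemma}

\begin{proof}
Consider a component $\mu'$ as in Theorem~\ref{t1}. Its stabilizer is a closed subgroup containing $A$. Suppose that $\alpha,\beta\in\Psi$ and $\alpha+\beta\in\Phi$. Conjugating the commutator in (d) by $A$, we find in the stabilizer elements
$$
\exp\bigl(st^2[E_\alpha,E_\beta]+O(t^3)\bigr),\qquad t\to+0,
$$
with a fixed $s\ne0$. Hence $\mu'$ is $U_{\alpha+\beta}$-invariant, and in particular $\alpha+\beta\in\Psi$. In an irreducible system of rank at least two, every root is a sum of two roots. So if $\Psi=\Phi$, then $\mu'$ is invariant under all root groups and equals $m$.

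It remains to prove that $\Psi=-\Psi$. A transformation and its inverse have equal entropy, so (c) gives $\sum_{\alpha\in\Psi}s_\alpha\alpha=0$. Put $\gamma=\sum_{\beta\in\Psi}\beta$ and fix $\alpha\in\Psi$. The roots other than $\pm\alpha$ split into $\alpha$-strings, and $\Psi$ meets each string in an upper segment, possibly empty. The sum of $\dv{\beta}{\alpha}$ over such a segment is nonnegative. Therefore $\dv{\gamma}{\alpha}\geq0$, with strict inequality if $-\alpha\notin\Psi$. Since $\sum s_\alpha\dv{\gamma}{\alpha}=0$, the latter case does not occur.
\end{proof}

\begin{lemma}
\label{l3}
{\rm(i)} If $S\subset\Phi_X$ and $C$ is a $\sigma$-compact subset of $\{z\in\Omega_0:\Psi(z)\cap S=\varnothing\}$, then $V_S$ is a strong carrier of $\mu$ at $C$.

{\rm(ii)} If a measure $\sigma\leq\mu$ is $U_\alpha$-invariant, then $\alpha\in\Psi(z)$ for $\sigma$-almost all $z$.
\end{lemma}

\begin{proof}
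(i) Let $\alpha\in S$. If $z\in C$ and $zn(x)\in\Omega_0$, then $x_\alpha=0$ by (a) and (b). Thus the hyperplane $x_\alpha=0$ is a carrier at $C$, and we apply Lemma~\ref{l1}.

(ii) By (a), the translates of $\{z\in\Omega_0:\alpha\notin\Psi(z)\}$ under $U_\alpha$ are pairwise disjoint. They all have the same $\sigma$-measure, which must therefore be zero. Also $\sigma(\Omega\setminus\Omega_0)=0$, because $\sigma\leq\mu$.
\end{proof}

\section{Localized vectors}
\label{s3}

We write $(R(g)f)(z)=f(zg)$ and regard the elements of $\g$ as vector fields on $\Omega$. The scalar product and the norm in any $L^2$ space are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$.

Fix a nondegenerate sequence and drop the index $j$. Put
$$
h=|\lambda|^{-1},\qquad\varepsilon=h^{1/2},\qquad\nu_h=h\lambda,\qquad\nu=\lim\nu_h,\qquad c_\alpha=\alpha(\nu)\neq0.
$$
The parameter of a unitary spherical representation has bounded imaginary part, and its complex conjugate lies in its Weyl orbit. Since $\nu$ is regular, $\lambda$ is real for small $h$. The subrepresentation of $L^2(\Omega)$ generated by $\varphi$ is then the irreducible unitary principal series (see~\cite{Kn,SV1}). It is realized on $L^2(K/M)$, where $M$ is the centralizer of $\ga$ in $K$, by
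\begin{equation}
(R(g)f)(u)=e^{-\dv{i\lambda+\rho}{\mathsf H(g^{-1}u)}}f(\mathsf k(g^{-1}u)),\qquad u\in K.
\label{ps}
\end{equation}
Here $\mathsf k(g)\in K$ and $\mathsf H(g)\in\ga$ are the Iwasawa components of $g$, and $\rho$ is half the sum of the positive roots. In this way, we identify smooth functions on $K/M$ with certain smooth functions on $\Omega$. The identification is isometric and takes the constant $1$ to $\varphi$.

For $Z\in\g$, define a symmetric operator on $C^\infty(\Omega)$ by
$$
Y_Z=-ihZ-\dv{\nu_h}{Z}.
$$
For $a\in C^\infty(\Omega)$, regarded as a multiplication operator, and $g\in A$, we have
\begin{equation}
[Y_Z,a]=-ih\,(Za),\qquad Y_ZR(g)=R(g)Y_{\Ad(g^{-1})Z}.
\label{comm}
\end{equation}
Differentiating~(\ref{ps}), we see that on $K/M$
\begin{equation}
-ihZ=\dv{\Ad(u)\nu_h}{Z}-ihD_Z,
\label{der}
\end{equation}
where $D_Z$ is a first-order differential operator independent of $h$.

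Let $d$ be the number of positive roots. Near the base point of $K/M$, we use the coordinates $\theta\in\R^d$ given by $u=\exp\sum_{\alpha>0}\theta_\alpha(E_{-\alpha}-E_\alpha)$. We multiply functions by the square root of the density of the invariant measure, so that the scalar product becomes that of $L^2(\di\theta)$. We have
$$
\Ad(u)\nu_h=\nu_h+\sum\nolimits_{\alpha>0}\alpha(\nu_h)\theta_\alpha(E_\alpha+E_{-\alpha})+O(|\theta|^2).
$$
Let $\alpha>0$ and $H\in\ga$. At $\theta=0$, the vector field part of $D_Z$ equals $-\partial_\alpha$ for $Z=E_{-\alpha}$ and vanishes for $Z=E_\alpha$ and $Z=H$. Therefore
\begin{equation}
Y_{E_\alpha}\equiv\alpha(\nu_h)\theta_\alpha,\qquad
Y_{E_{-\alpha}}\equiv\alpha(\nu_h)\theta_\alpha+ih\partial_\alpha,\qquad
Y_H\equiv0
\label{loc}
\end{equation}
modulo operators of the form
\begin{equation}
r_2(\theta)+h\,r_1(\theta)\cdot\partial+h\,r_0(\theta).
\label{rem}
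\end{equation}
Here the $r_l$ are bounded in $C^\infty$ uniformly in $h$, and $r_l(\theta)=O(|\theta|^l)$.

\begin{defin}
For $\psi\in C_0^\infty(\R^d)$ and small $r>0$, let $\psi_r$ be the vector given in the above coordinates by $r^{-d/2}\psi(\theta/r)$. The {\it localized vector with profile $\psi$} is
$$
J_h\psi=\Bigl(e^{\frac i2\sum_{\alpha>0}c_\alpha\theta_\alpha^2}\,\psi\Bigr)_\varepsilon\in C^\infty(\Omega).
$$
\end{defin}

For fixed profiles and small $h$, we have $(J_h\psi,J_h\psi')=(\psi,\psi')$. Define operators $Q_Z$ on $L^2(\R^d)$, linear in $Z$, by
$$
Q_{E_\alpha}=c_\alpha\theta_\alpha,\qquad Q_{E_{-\alpha}}=i\partial_\alpha\quad(\alpha>0),\qquad Q_H=0\quad(H\in\ga).
$$
Then $[Q_{E_\alpha},Q_{E_{-\alpha}}]=-ic_\alpha$ for every root $\alpha$, and the unitary operators $e^{iQ_Z}$ act irreducibly.

\begin{lemma}
\label{l4}
Let $\psi\in C_0^\infty(\R^d)$ and $Z,Z_1,\ldots,Z_l\in\g$, with $Z$ in the span of the root vectors. Then, as $h\to0$,
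\begin{align}
&\|\varepsilon^{-l}Y_{Z_1}\cdots Y_{Z_l}J_h\psi-J_hQ_{Z_1}\cdots Q_{Z_l}\psi\|\to0,\label{mom}\\
&\|R(\exp\varepsilon Z)J_h\psi-J_he^{iQ_Z}\psi\|\to0.\label{weyl}
\end{align}
\end{lemma}

\begin{proof}
After the substitution $\theta\to\varepsilon\theta$, the operator~(\ref{rem}) has coefficients of order $\varepsilon^2$. Conjugation by the quadratic phase turns $c_\alpha\theta_\alpha+i\partial_\alpha$ into $i\partial_\alpha$. So $\varepsilon^{-1}Y_{Z_i}$ acts on profiles as a differential operator whose coefficients converge to those of $Q_{Z_i}$, with all derivatives, on compact sets. This gives~(\ref{mom}), uniformly on bounded subsets of $C_0^\infty$.

The profiles $\psi^s=e^{isQ_Z}\psi$, $0\leq s\leq1$, form such a subset, and $\varepsilon Z=i\varepsilon^{-1}Y_Z$. Hence the derivative in $s$ of $R(\exp(-s\varepsilon Z))J_h\psi^s$ tends to zero uniformly, and (\ref{weyl}) follows.
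\end{proof}

Fix a basis of $\g$ consisting of the $E_\alpha$ and a basis of $\ga$. Let $l_0$ be the largest degree of the basic invariant polynomials on $\g$, and put
$$
\delta(w)=\sum_{l=1}^{l_0}\ \sum_{Z_1,\ldots,Z_l}\|Y_{Z_1}\cdots Y_{Z_l}w\|,
$$
where the $Z_i$ run over the basis.

\begin{lemma}
\label{l5}
For $a\in C^\infty(\Omega)$ and $H\in\ga$, there is a constant $C_{a,H}$ such that
$$
|((Ha)w,w)|\leq C_{a,H}\,\delta(w)(1+\delta(w))
$$
for all small $h$ and all smooth unit vectors $w$ in the representation generated by $\varphi$.
\end{lemma}

\begin{proof}
Let $P(\xi)$ be a real homogeneous basic invariant on $\g$. Write it as a polynomial in the coordinates $\dv{\xi}{Z}$ and substitute $-ihZ$ for them, with symmetric ordering. The resulting operator $\hat P$ is symmetric and belongs to the center of the enveloping algebra. It multiplies $w$ by a real number, and so $([\hat P,a]w,w)=0$.

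Symmetric ordering commutes with shifts of the variables by scalars. Taylor's formula at $\nu_h$ therefore gives
$$
\hat P=P(\nu_h)+Y_{\nabla P(\nu_h)}+\hat P',
$$
where $\hat P'$ is a combination, with bounded coefficients, of monomials in the $Y_Z$ of degrees from $2$ to $l_0$. By~(\ref{comm}), $((\nabla P(\nu_h)a)w,w)$ is then a combination, with bounded coefficients, of terms $((Za)Y'w,Y''w)$. Here $Y'$ and $Y''$ are monomials, at least one of which has positive degree. Such a term does not exceed $\sup|Za|\,\delta(w)(1+\delta(w))$ in modulus.

By Chevalley's theorem, the gradients of the basic invariants at a regular point of $\ga$ form a basis of $\ga$. Since $\nu$ is regular, $H$ is a combination of the vectors $\nabla P(\nu_h)$ with bounded coefficients.
\end{proof}

The next statement is a version of the microlocal lift of~\cite{Z,SV1}.

\begin{theorem}
\label{t2}
After passing to a subsequence, there is an $A$-invariant probability measure $\mu$ on $\Omega$ such that
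\begin{equation}
(aJ_h\psi,J_h\psi')\to\mu(a)\,(\psi,\psi')
\label{lift}
\end{equation}
for all $a\in C(\Omega)$ and $\psi,\psi'\in C_0^\infty(\R^d)$. If $a$ is $K$-invariant, then $(a\varphi,\varphi)\to\mu(a)$.
\end{theorem}

\begin{proof}
By a diagonal argument, we may assume that the left-hand side of~(\ref{lift}) always converges. Its limit defines a bounded operator on $L^2(\R^d)$, which depends linearly and positively on $a$ and is the identity for $a=1$. The functions $R(\exp\varepsilon Z)a$ converge uniformly to $a$. By~(\ref{weyl}), the limit operator thus commutes with all $e^{iQ_Z}$ and is a scalar $\mu(a)$.

By~(\ref{mom}), $\delta(J_h\psi)\to0$. Lemma~\ref{l5} then gives $\mu(Ha)=0$ for all smooth $a$ and all $H\in\ga$, so $\mu$ is $A$-invariant. The last assertion is proved in Appendix~A.
\end{proof}

In the rest of the paper, $\mu$ denotes this measure.

\section{Tensor products}
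\label{s4}

Fix a minuscule $X$. We parametrize the group opposite to $N_X$ by
$$
\bar n(y)=\exp\sum\nolimits_{\alpha\in\Phi_X}c_\alpha^{-1}y_\alpha E_{-\alpha},\qquad y\in\R^k.
$$
Let $q$ and $p=-i\partial/\partial q$ be the position and momentum operators on $L^2(\R^k)$.

We shall use the following observation several times. A bounded operator commuting with all $e^{iy\cdot q}$ has the form $f(q)$ with $f\in L^\infty$. If its conjugates by $e^{ix\cdot p}$ depend on $x$ continuously in norm, then $f$ has a uniformly continuous representative. We call $f(0)$ the {\it value of the operator at the origin}. The same applies with $q$ and $p$ interchanged.

\begin{theorem}
\label{t3}
There is a positive linear map $W$ from $C(\Omega\times\Omega)$ to the bounded operators on $L^2(\R^k)$ such that $W(1)=1$ and, for all $a,b\in C(\Omega)$,
\begin{align}
e^{ix\cdot p}\,W(a\otimes b)\,e^{-ix\cdot p}&=W(a\otimes R(n(x))b),\label{cov1}\\
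e^{iy\cdot q}\,W(a\otimes b)\,e^{-iy\cdot q}&=W(R(\bar n(y))a\otimes b).\label{cov2}
\end{align}
The operator $W(a\otimes1)$ is a continuous function of $p$ with value $\mu(a)$ at the origin. The operator $W(1\otimes b)$ is a continuous function of $q$ with value $\mu(b)$ at the origin.
\end{theorem}

\begin{proof}
Put $\tau=\log(1/\varepsilon)$, which is the Ehrenfest time, and $g_h=\exp\tau X$. For $F\in C(\Omega\times\Omega)$, let
$$
F_h(z)=F(zg_h,\,zg_h^{-1}).
$$
Along a further subsequence, the limits
$$
(\tilde W(F)\psi,\psi')=\lim\,(F_hJ_h\psi,J_h\psi')
$$
exist. They define a positive map $\tilde W$, with $\tilde W(1)=1$, into the bounded operators on $L^2(\R^d)$. Since $g_hn(x)g_h^{-1}=n(x/\varepsilon)$ and $g_h\bar n(y)g_h^{-1}=\bar n(\varepsilon y)$, we have
\begin{align*}
F_h(zn(\varepsilon x))&=F(zg_hn(\varepsilon^2x),\,zg_h^{-1}n(x)),\\
F_h(z\bar n(\varepsilon y))&=F(zg_h\bar n(y),\,zg_h^{-1}\bar n(\varepsilon^2y)).
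\end{align*}
The factors containing $\varepsilon^2$ disappear in the limit by the uniform continuity of $F$. In view of~(\ref{weyl}), $\tilde W$ satisfies (\ref{cov1}) and~(\ref{cov2}) with
$$
p_\alpha=Q_{E_\alpha},\qquad q_\alpha=c_\alpha^{-1}Q_{E_{-\alpha}},\qquad\alpha\in\Phi_X.
$$
These are $k$ canonical pairs acting in different variables. Fourier transformations and dilations in these variables identify $L^2(\R^d)$ with $L^2(\R^k)\otimes L^2(\R^{d-k})$ so that $p$ and $q$ become the standard operators on the first factor. This identification preserves the Schwartz space. Fix a Schwartz unit vector $\psi^0$ in the second factor, and let $W$ be the compression of $\tilde W$ to $L^2(\R^k)\otimes\psi^0$. Then (\ref{cov1}) and~(\ref{cov2}) hold, and they imply that the two marginals are continuous functions of $p$ and of $q$.

It remains to compute the values at the origin. It suffices to do so for smooth $a$ and $b$. Let $\psi\in C_0^\infty(\R^d)$ be a unit vector, and set
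$$
w_t=R(\exp tX)J_h\psi,\quad 0\leq t\leq\tau,\qquad
\eta(\psi)=\sum_{l=1}^{l_0}\ \sum_{\alpha_1,\ldots,\alpha_l\in\Phi_X}\|Q_{E_{-\alpha_1}}\cdots Q_{E_{-\alpha_l}}\psi\|.
$$
The map $\Ad(\exp(-tX))$ multiplies $E_{-\alpha}$, $\alpha\in\Phi_X$, by $e^t$. It multiplies every other basis vector by $1$ or $e^{-t}$. Since $\varepsilon e^t\leq1$, relations (\ref{comm}) and~(\ref{mom}) give
$$
\delta(w_t)\leq\varepsilon e^t\bigl(\eta(\psi)+o(1)\bigr)+O(\varepsilon)
$$
uniformly in $t$. The last term accounts for the monomials containing at least one of the other basis vectors.

The derivative of $(bw_t,w_t)$ is $-((Xb)w_t,w_t)$. We estimate it by Lemma~\ref{l5} and integrate, using $\int_0^\tau\varepsilon e^t\,\di t\leq1$ and $\varepsilon\tau\to0$. At the endpoints,
$$
(bw_0,w_0)\to\mu(b),\qquad(bw_\tau,w_\tau)=((1\otimes b)_hJ_h\psi,J_h\psi).
$$
Consequently,
$$
|(\tilde W(1\otimes b)\psi,\psi)-\mu(b)|\leq C_{b,X}\,\eta(\psi)(1+\eta(\psi)).
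$$
The constant is independent of $\psi$, so the inequality extends by continuity to all Schwartz unit vectors. Apply it to $\psi=r^{-k/2}\chi(q/r)\otimes\psi^0$, where $\chi\in C_0^\infty(\R^k)$ and $\|\chi\|=1$. As $r\to0$, we have $\eta(\psi)\to0$, while the matrix element tends to the value of $W(1\otimes b)$ at the origin. This value is thus $\mu(b)$.

Replacing $X$ by $-X$ in this computation interchanges the roles of $q$ and $p$ and gives the assertion about $W(a\otimes1)$.
\end{proof}

By the Riesz representation theorem, $W$ extends to a positive map on bounded Borel functions, and (\ref{cov1}) and~(\ref{cov2}) remain valid. By~(\ref{cov1}), the function of $q$ representing $W(1\otimes b)$ is $\mu(R(n(q))b)$. Since a measure is determined by its values on continuous functions, for every Borel set $B\subset\Omega$ we obtain
\begin{equation}
W(1\otimes1_B)=\mbox{multiplication by }\mu(B\,n(-q)).
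\label{marg}
\end{equation}

\section{Duality theorem}
\label{s5}

The following result resembles the Paley--Wiener theorem in the scheme of~\cite{S}. Note that the dual cone of a subspace $V$ is its annihilator $V^\perp$.

\begin{theorem}
\label{t4}
Let a linear subspace $V\subset\R^k$ be a carrier of $\mu$ at $C$. Then there is a measure $\sigma\leq\mu$, of mass at least $\mu(C)$, that is invariant under $\bar n(V^\perp)$.
\end{theorem}

\begin{proof}
The set $B=C\,n(\R^k)$ is $\sigma$-compact and $N_X$-invariant. For $a\in C(\Omega)$, put
$$
T(a)=W(a\otimes1_B).
$$
By~(\ref{cov1}), $T(a)$ commutes with all $e^{ix\cdot p}$. By~(\ref{cov2}), its conjugates by $e^{iy\cdot q}$ depend on $y$ continuously in norm. Hence it is a continuous function of $p$, and we let $\sigma(a)$ be its value at the origin. For $a\geq0$, we have $0\leq T(a)\leq W(a\otimes1)$. Theorem~\ref{t3} therefore shows that $\sigma$ is a measure and $\sigma\leq\mu$. By~(\ref{marg}), $T(1)$ is the scalar $\mu(B)$, so $\sigma$ has mass $\mu(B)\geq\mu(C)$.

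Let $\Delta\subset\R^k$ be an open set with $\Delta+V=\Delta$, and put $B_\Delta=C\,n(\Delta)$. Then $B_\Delta n(-q)=C\,n(\Delta-q)$. If $q\notin\Delta$, then $\Delta-q$ is disjoint from $V$, and this set is $\mu$-null because $V$ is a carrier. If $q\in\Delta$, then $\Delta-q$ contains $V$, and for the same reason this set differs from $B$ by a null set. Let $\Pi$ be the projection $1_\Delta(q)$. Formula~(\ref{marg}) now gives
$$
W(1\otimes1_{B_\Delta})=\mu(B)\,\Pi,\qquad W(1\otimes1_{B\setminus B_\Delta})=\mu(B)\,(1-\Pi).
$$
For $0\leq a\leq1$, we thus have a decomposition
$$
T(a)=T_1+T_2,\qquad0\leq T_1\leq\Pi,\qquad0\leq T_2\leq1-\Pi.
$$
These inequalities force $T_1=\Pi T_1\Pi$ and $T_2=(1-\Pi)T_2(1-\Pi)$. Hence $T(a)$ commutes with $\Pi$.

The projections $\Pi$ generate the von Neumann algebra of all bounded measurable functions of $q$ that are constant along $V$. This algebra contains $e^{iy\cdot q}$ for $y\in V^\perp$. For such $y$, relation~(\ref{cov2}) yields $T(R(\bar n(y))a)=T(a)$. Taking the values at the origin, we conclude that $\sigma$ is invariant under $\bar n(y)$.
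\end{proof}

For strong carriers, the duality becomes an inequality between the weights of ergodic components.

\begin{theorem}
\label{t5}
For every minuscule $X$ and every $S\subset\Phi_X$,
$$
\mu\{z:\Psi(z)\cap S=\varnothing\}\ \leq\ \mu\{z:\Psi(z)\supset S\}.
$$
\end{theorem}

\begin{proof}
Let $C\subset\Omega_0$ be a $\sigma$-compact subset of the set on the left, of the same measure. By Lemma~\ref{l3}(i), $V_S$ is a carrier of $\mu$ at $C$. The group $\bar n(V_S^\perp)$ is the product of the $U_{-\alpha}$, $\alpha\in S$. Let $\sigma$ be the measure given by Theorem~\ref{t4}. By Lemmas~\ref{l3}(ii) and~\ref{l2}, we have $\Psi(z)=-\Psi(z)\supset S$ for $\sigma$-almost all $z$. The right-hand side is therefore at least $\sigma(\Omega)\geq\mu(C)$.
\end{proof}

\section{Haar component}
\label{s6}

We now combine these inequalities for all minuscule $X$. Call a subsystem {\it maximal} if it is maximal among the subsystems different from $\Phi$.

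\begin{lemma}
\label{l6}
Suppose that $\Phi$ is not of type $G_2$, $F_4$, or $E_8$. To each maximal subsystem $\Psi$, one can assign an integer $\ell(\Psi)\geq0$ and a minuscule $X$ so that every maximal subsystem $\Psi'\supset\Phi_X\setminus\Psi$ has $\ell(\Psi')<\ell(\Psi)$. In type $A_{n-1}$, there are $2^{n-1}-1$ maximal subsystems, and one can take $\ell=0$ for all of them.
\end{lemma}

The cases are checked in Appendix~B. The following theorem is our main result.

\begin{theorem}
\label{t6}
Let $G$ be a connected linear simple Lie group that is split over $\R$, has rank at least two, and is not of type $G_2$, $F_4$, or $E_8$. There is a constant $c>0$, depending only on the root system, with the following property. For every cocompact lattice $\Gamma\subset G$ and every nondegenerate sequence of normalized joint eigenfunctions $\varphi_j$ on $\Gamma\backslash G/K$, every weak limit of the measures $|\varphi_j|^2m$ dominates $c\,m$, and so does its lift $\mu$. For $G=\SL_n(\R)$, one can take $c=2^{1-n}$.
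\end{theorem}

\begin{proof}
Pass to a subsequence that realizes the given weak limit and for which Theorem~\ref{t2} holds. Let $w_0$ be as in Lemma~\ref{l2} and let $L$ be the number of maximal subsystems. For a maximal $\Psi$, put $w(\Psi)=\mu\{z:\Psi(z)\subset\Psi\}$.

Apply Theorem~\ref{t5} with the element $X$ of Lemma~\ref{l6} and $S=\Phi_X\setminus\Psi$. The left-hand side is at least $w(\Psi)$. A subsystem containing $S$ either equals $\Phi$ or lies in a maximal subsystem containing $S$. Therefore
$$
w(\Psi)\leq w_0+\sum_{\ell(\Psi')<\ell(\Psi)}w(\Psi').
$$
By induction on $\ell$, we get $w(\Psi)\leq(1+L)^{\ell(\Psi)}w_0$. On the other hand, $1\leq w_0+\sum_\Psi w(\Psi)$. Hence
$$
w_0\geq c=\Bigl(1+\sum\nolimits_\Psi(1+L)^{\ell(\Psi)}\Bigr)^{-1},
$$
and $c=2^{1-n}$ in type $A_{n-1}$. Lemma~\ref{l2} gives $\mu\geq c\,m$.

Finally, let $a\geq0$ be continuous and let $a^K$ be its average over $K$. Since $\varphi$ is $K$-invariant, Theorem~\ref{t2} shows that
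$$
(a\varphi,\varphi)=(a^K\varphi,\varphi)\to\mu(a^K)\geq c\,m(a).
$$
This proves the theorem. Inequality~(\ref{main}) follows by approximating $1_O$ from below by continuous functions.
\end{proof}

\section{Conclusion}
\label{s7}

An entropy bound controls only an average over the ergodic components of a quantum limit. Theorem~\ref{t5} compares the weights of particular families of components, and this is why large compact orbits are no longer an obstacle. In $\SL_n(\R)$, a component on a compact orbit of a maximal block diagonal subgroup may have nearly maximal entropy in most directions. In one frame, however, its carrier is $\{0\}$, and this alone forces a Haar component of at least the same weight.

We have not proved quantum unique ergodicity, which would require $c=1$. For lattices defined by division algebras, the arithmetic information used in~\cite{AS} gives larger constants when $n$ is large. Regularity of $\nu$ is used throughout Sec.~\ref{s3}, so sequences approaching a wall are not covered. The groups $G_2$, $F_4$, and $E_8$ have no minuscule elements, and for them the existence of a Haar component remains open.

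\section*{Appendix A. Proof of the last assertion of Theorem~\ref{t2}}

We may assume that the $K$-invariant function $a$ is real and smooth. Put $\kappa_h=(a\varphi,\varphi)$. We first show that
\begin{equation}
(af,f)-\kappa_h\|f\|^2\to0\quad\mbox{for every fixed }f\in L^2(K/M).
\label{a1}
\end{equation}

Let $\Pi_h$ be the orthogonal projection onto the representation generated by $\varphi$. It commutes with $G$. The $K$-fixed vectors of this representation are the multiples of $\varphi$, so $\Pi_h(a\varphi)=\kappa_h\varphi$. Consider an operator $\Xi=(-ihZ_1)\cdots(-ihZ_l)$. By~(\ref{der}), $\Xi\varphi$ converges in $L^2(K/M)$ to
$$
f(u)=\prod\nolimits_{i}\dv{\Ad(u)\nu}{Z_i}.
$$
In particular, all vectors of this form are bounded, and Leibniz's rule gives $\|[\Xi,a]\varphi\|=O(h)$. Hence $\Pi_h(a\,\Xi\varphi)=\kappa_h\Xi\varphi+O(h)$, and so $\|\Pi_h(af)-\kappa_hf\|\to0$.

Since $\nu$ is regular, the map $u\mapsto\Ad(u)\nu$ is injective on $K/M$. By the Stone--Weierstrass theorem, the above products span a dense subspace of $L^2(K/M)$. The operators $\Pi_ha-\kappa_h$ are uniformly bounded, and (\ref{a1}) follows.

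We next connect fixed vectors with localized ones. Fix a unit vector $\psi\in C_0^\infty(\R^d)$ and a small $r_0>0$, and put $I(r)=(a\psi_r,\psi_r)$ for $\varepsilon\leq r\leq r_0$. For $\alpha>0$, let
$$
Y'_\alpha=\alpha(\nu_h)^{-1}Y_{E_\alpha},\qquad Y''_\alpha=Y_{E_{-\alpha}-E_\alpha}.
$$
The vector $E_{-\alpha}-E_\alpha$ is tangent to $K$ and hence orthogonal to $\Ad(u)\nu_h$. By~(\ref{der}), the remainder~(\ref{rem}) for $Y''_\alpha$ therefore has no term $r_2$. Using (\ref{loc}) and $h\leq r^2$, we obtain
\begin{equation}
Y'_\alpha\chi_r=r\,(\theta_\alpha\chi+r\chi')_r,\qquad
Y''_\alpha\chi_r=\frac hr\,(i\partial_\alpha\chi+r\chi'')_r.
\label{a2}
\end{equation}
Here $\chi'$ and $\chi''$ stay in a bounded subset of $C_0^\infty$ when $\chi$ does, uniformly in $h$ and $r$.

The operator
$$
\Lambda=\frac1{2ih}\sum\nolimits_{\alpha>0}(Y'_\alpha Y''_\alpha+Y''_\alpha Y'_\alpha)
$$
is skew-symmetric on $C^\infty(\Omega)$. By~(\ref{a2}),
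$$
\Lambda\psi_r=\bigl((\theta\cdot\partial+d/2)\psi\bigr)_r+O(r)=-r\,\frac{\di\psi_r}{\di r}+O(r)
$$
in $L^2$. Hence $rI'(r)=([\Lambda,a]\psi_r,\psi_r)+O(r)$. By (\ref{comm}) and~(\ref{a2}), the commutator term is bounded by a constant times
$$
\sum\nolimits_{\alpha>0}\bigl(\|Y'_\alpha\psi_r\|+\|Y''_\alpha\psi_r\|\bigr)=O(r+h/r)=O(r).
$$
Thus $I'$ is bounded uniformly in $h$, and $I(r)-I(\varepsilon)=O(r)$.

The vector $\psi_\varepsilon$ is localized and has a fixed profile of norm one, so $I(\varepsilon)\to\mu(a)$ by~(\ref{lift}). For fixed $r$, (\ref{a1}) gives $I(r)-\kappa_h\to0$. Consequently, $\limsup|\kappa_h-\mu(a)|=O(r)$. Letting $r\to0$ completes the proof.

\section*{Appendix B. Proof of Lemma~\ref{l6}}

We use the Borel--de Siebenthal list of maximal subsystems~\cite{BS}, which is recalled below in each case.

Suppose first that $\Psi=\{\alpha:\alpha(X)=0\}$ for a minuscule $X$. We call such a subsystem {\it basic}. In this case, $\Phi_X\setminus\Psi=\Phi_X$. The vectors $E_{\pm\alpha}$, $\alpha\in\Phi_X$, generate a subalgebra that is an ideal and hence equals $\g$. So no maximal subsystem contains $\Phi_X$, and we may take $\ell(\Psi)=0$.

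{\it Type $A_{n-1}$.} The maximal subsystems correspond to the $2^{n-1}-1$ partitions of $\{1,\ldots,n\}$ into two nonempty blocks. All of them are basic.

{\it Type $B_r$.} The maximal subsystems are $\Psi_J=D_J\times B_{J^c}$, where $J$ is a nonempty subset of $\{1,\ldots,r\}$. Thus $\Psi_J$ consists of the roots $\pm e_i\pm e_j$ with $i,j\in J$ and of all roots supported in $J^c$. Take $X=e_i$ with $i\in J$. Then
$$
\Phi_X\setminus\Psi_J=\{e_i\}\cup\{e_i\pm e_j:j\notin J\}.
$$
If this set lies in $\Psi_{J'}$, then $J'\subset J\setminus\{i\}$. We put $\ell(\Psi_J)=|J|-1$.

{\it Type $C_r$.} The maximal subsystems are the basic ones of type $A_{r-1}$ and the systems $C_J\times C_{J^c}$ with both blocks nonempty. For the latter, take $X=\frac12\sum e_i$. Then $\Phi_X\setminus\Psi$ consists of the roots $e_i+e_j$ with $i\in J$ and $j\notin J$. These roots connect all the indices, so they lie in no system $C_{J'}\times C_{J'^c}$. We put $\ell=1$.

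{\it Type $D_r$, $r\geq4$.} The maximal subsystems are the basic ones of type $A_{r-1}$ and the systems $\Psi_J=D_J\times D_{J^c}$ with $1\leq|J|\leq r/2$. For the latter, take $X=e_i$ with $i\in J$. Then $\Phi_X\setminus\Psi_J=\{e_i\pm e_j:j\notin J\}$. If this set lies in $\Psi_{J'}$, then $J^c\cup\{i\}$ lies in one block of $\Psi_{J'}$. This block has more than $r/2$ elements, so $|J'|<|J|$. We put $\ell(\Psi_J)=|J|$.

{\it Types $E_6$ and $E_7$.} Here $|\Phi_X|=16$ and $27$ respectively. Up to sign and normalization, the minuscule elements are the weights of the representations of dimensions $27$ and $56$. The table lists the maximal subsystems and the irreducible constituents of these representations~\cite{Sl}. Repetitions, duals, and permutations of equal factors are omitted.
$$
\begin{array}{c|c|c|c}
\Phi&\Psi&\mbox{constituents}&|\Phi_X\cap\Psi|\\ \hline
E_6&D_5&1,\ 10,\ 16&0,\ 8,\ 10\\
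&A_1\times A_5&(2,6),\ (1,15)&6,\ 8\\
&A_2\times A_2\times A_2&(3,3,1)&4\\ \hline
E_7&E_6&1,\ 27&0,\ 16\\
&A_1\times D_6&(2,12),\ (1,32)&11,\ 15\\
&A_2\times A_5&(3,6),\ (1,20)&7,\ 9\\
&A_7&28&12
\end{array}
$$
The last column is obtained by adding the contributions of the factors. A weight of the $i$th exterior power of the standard representation of $A_r$ contributes $i(r+1-i)$. A vector weight of $D_r$ contributes $2r-2$, and a half-spin weight contributes $r(r-1)/2$. A minuscule weight of $E_6$ contributes $16$.

For each $\Psi$, choose $X$ with the smallest value in its row. In $E_6$, the subsystems $D_5$ are basic. For the other two types, $|\Phi_X\setminus\Psi|\geq10$, so $\Psi'$ can only be of type $D_5$, and we put $\ell=1$.

In $E_7$, the subsystems $E_6$ are basic. For $A_1\times D_6$ and $A_2\times A_5$, we have $|\Phi_X\setminus\Psi|\geq16$, so $\Psi'$ can only be of type $E_6$, and we put $\ell=1$. For $A_7$, we have $|\Phi_X\setminus\Psi|=15$, so $\Psi'$ is of type $E_6$ or $A_1\times D_6$, and we put $\ell=2$. This exhausts the cases.

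\end{document}
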